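\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Or}{\mathrm O}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\title{\bfseries Nearly geodesic hypersurfaces in non-arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the closed hyperbolic manifolds of Gromov--Piatetski-Shapiro, Agol and Belolipetsky--Thomson, in every dimension $d\ge3$, contain equidistributed sequences of closed $\pi_1$-injective hypersurfaces whose principal curvatures tend to zero at a polynomial rate. We also construct nearly geodesic submanifolds of higher codimension, and we approximate the hyperbolic metric of these manifolds by cubulations.
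\end{abstract}

\tableofcontents

\section{Introduction}
Let $M=\Pi\backslash\HH^d$ be a closed hyperbolic manifold of dimension $d\ge3$. If $M$ is not arithmetic, it has only finitely many closed totally geodesic hypersurfaces \cite{BFMS} (see also \cite{MM} for $d=3$). Our aim is to find out whether this scarcity persists when the hypersurfaces may bend slightly. We begin with hypersurfaces, and then turn to higher codimension and to cubulations.

\paragraph{Nearly geodesic hypersurfaces.}
In dimension three it does not persist. By the work of Kahn and Markovi\'c \cite{KM}, every closed $M$ contains closed surfaces with arbitrarily small principal curvatures, and these can be chosen to equidistribute \cite{Lab,LN}. No such general construction of hypersurfaces is known for $d\ge4$. Al Assal and Lowe \cite{AL} studied asymptotically geodesic sequences and asked about their existence in higher dimensions. Han and Jiang \cite{HJ} constructed sequences of hypersurfaces that are asymptotically geodesic, but not totally geodesic, in arithmetic manifolds of simplest type. To our knowledge, it has remained open whether any non-arithmetic manifold of dimension $d\ge4$ contains such a sequence. We show that the classical ones do.

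An immersion $\phi\colon S\to M$ of a closed connected hyperbolic $k$-manifold is called \emph{$\eps$-geodesic} if
$$|\phi^*g_M-g_S|\le\eps\qquad\text{and}\qquad|\nabla d\phi|\le\eps$$
at every point. Its second fundamental form is then $O(\eps)$. The map $x\mapsto d\phi(T_xS)$ sends the normalized volume of $S$ to a probability measure on the Grassmann bundle $\Gr_k(M)$. A sequence of immersions \emph{equidistributes} if these measures converge to the uniform one.

We call $M$ \emph{foldable} if it can be cut along a totally geodesic hypersurface and mapped continuously into an arithmetic orbifold of simplest type, totally geodesically on each part. The precise meaning is given in Definition~\ref{def:fold}. By Proposition~\ref{prop:examples}, this class contains the hybrids of Gromov and Piatetski-Shapiro \cite{GPS} and the doubles of Agol \cite{Agol} and Belolipetsky--Thomson \cite{BT}.

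\begin{Thm}\label{thm:main}
Let $M$ be a closed foldable hyperbolic manifold of dimension $d\ge3$. There are constants $C,\delta>0$ and an equidistributing sequence of $\pi_1$-injective $\eps_j$-geodesic immersions $\phi_j\colon S_j\to M$, with $\dim S_j=d-1$, such that
$$\eps_j\to0\qquad\text{and}\qquad \eps_j\le C\vol(S_j)^{-\delta}.$$
\end{Thm}

\begin{Cor}\label{cor:nonarith}
For every $d\ge4$ there is a closed non-arithmetic hyperbolic $d$-manifold containing a sequence of closed $\pi_1$-injective hypersurfaces whose principal curvatures tend uniformly to zero, and none of which is homotopic to a totally geodesic hypersurface.
\end{Cor}

So there is no dimension in which the arithmeticity criterion of \cite{BFMS} extends to asymptotically geodesic hypersurfaces.

\paragraph{Generalization.}
The hypersurfaces we construct are themselves foldable, so the construction can be repeated.

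\begin{Thm}\label{thm:general}
Let $M$ be a closed foldable hyperbolic $d$-manifold and let $2\le k\le d-1$. There is an equidistributing sequence of $\pi_1$-injective $\eps_j$-geodesic immersions of closed hyperbolic $k$-manifolds into $M$, with $\eps_j\to0$. If $M$ is not arithmetic, then only finitely many members of any such sequence are homotopic into a proper closed totally geodesic submanifold.
\end{Thm}

\paragraph{Cubulations.}
Futer and Wise \cite{FW} conjectured, and Brody and Reyes \cite{BR} proved, that the hyperbolic metric can be approximated by cubulations when $d\le3$ or $M$ is arithmetic of simplest type. We extend this to non-arithmetic manifolds of every dimension. Cube complexes carry their combinatorial metric.

\begin{Thm}\label{thm:cube}
Let $M=\Pi\backslash\HH^d$ be closed and foldable, with $d\ge3$. For every $\lambda>1$ there is a proper cocompact action of $\Pi$ on a $\mathrm{CAT}(0)$ cube complex $X$, together with base points $x\in\HH^d$, $o\in X$ and constants $t,A>0$, such that
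$$\lambda^{-1}\dist(x,gx)-A\le t\cdot\dist_X(o,go)\le\lambda\dist(x,gx)+A\qquad\text{for all }g\in\Pi.$$
\end{Thm}

\paragraph{The method.}
We start from an idea of Torkaman and Zhang \cite{TZ}. They count the intersections of an equidistributing family of geodesic hypersurfaces with another submanifold by integrating a kernel against the family. The kernel may also record the angle, and they find that the angles equidistribute jointly with the intersection points.

We pull back a large family of geodesic hypersurfaces from the arithmetic orbifold to $M$. This gives closed piecewise geodesic hypersurfaces, sharply bent where they cross the cutting hypersurface. If the angles of arrival on the two sides have the same limiting distribution, one can hope to cut and reconnect the pieces so that all bends become small.

Two pieces can be joined only if they end on the same codimension-two submanifold, which we call a crease. The theorem in \cite[\S7]{TZ} averages over the intersection locus, whereas we need a statement for \emph{each} crease, including those that carry very few pieces. That statement is Proposition~\ref{prop:match}, and we prove it by summing the kernel over a lattice. The folding supplies the other requirement of the gluing: at every crease, the numbers of pieces on the two sides are exactly equal.

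\paragraph{Discussion on related works.}
Fisher, Lafont, Miller and Stover \cite{FLMS} showed that a closed totally geodesic hypersurface can pass between dissimilar blocks of a hybrid only at a right angle. This explains why bending is needed. Joining geodesic pieces by a matching obtained from equidistribution is the strategy of \cite{KM}. Adding variables to the quadratic forms of a hybrid appears in \cite{KRS}, and integral representations of hybrid lattices appear in \cite{Bal}. Cubulation by geodesic hypersurfaces goes back to \cite{BHW}. The use of Crofton's formula to approximate the metric is from \cite{BR}.

We do not settle the existence problem for all hyperbolic manifolds. The following cases are not addressed here.
\begin{itemize}
\item Manifolds with no decomposition into arithmetic blocks.
\item Gluings of arithmetic blocks by arbitrary isometries of their boundaries. Our count of pieces uses the integrality of the gluing maps.
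\item Manifolds with cusps, where distinct creases may come arbitrarily close to one another.
\end{itemize}

\paragraph{Notation.}
Constants implied in $O(\cdot)$ and $\gg$ depend only on $M$ and its folding, unless a subscript indicates otherwise. For a finite measure $\mu$, we write $\mu^1$ for its normalization.

\section{Foldings and the intersection kernel}\label{sec:kernel}

\paragraph{Quadratic spaces.}
Let $\FF$ be a totally real number field of degree $n$, with ring of integers $\OO$ and embeddings $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_n$. Let $(V,q)$ be a quadratic space over $\FF$ of signature $(N,1)$ at $\sigma_1$ and positive definite at the other embeddings. For an $\FF$-subspace $E\subseteq V$, put
$$E_i=E\otimes_{\sigma_i}\RR,\qquad E_\infty=E_1\oplus\dots\oplus E_n .$$
The space $V_\infty$ has dimension $D=n(N+1)$. It carries the real quadratic form $Q=\sum_iq^{\sigma_i}$, which equals $\mathrm{Tr}_{\FF/\mathbb Q}\,q$ on $V$. We write $\langle\cdot,\cdot\rangle$ for the bilinear form of $V_1$, and apply it to vectors of $V_\infty$ through their first component.

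We realize $\HH^N$ as a sheet of $\{q=-1\}$ in $V_1$, and $\HH^d$ as a sheet of the hyperboloid in $\RR^{d,1}$. For an $\OO$-lattice $\Lambda\subset V$ of full rank, $\Or^+(\Lambda)$ is the group of isometries of $V$ preserving $\Lambda$ and $\HH^N$. Lebesgue measure on $V_\infty$ is normalized so that $\Lambda$ has covolume one.

\paragraph{Foldings.}
Let $\Sigma\subset M$ be a closed embedded totally geodesic hypersurface, possibly disconnected or empty. Its lifts to $\HH^d$ are the \emph{walls}, and the closures of their complementary regions are the \emph{chambers}. Distinct walls are at distance at least some $c_0>0$.

\begin{Def}\label{def:fold}
A \emph{folding} of $M$ along $\Sigma$ consists of data $(\FF,V,q,\Lambda)$ as above, a homomorphism $\rho\colon\Pi\to\Or^+(\Lambda)$, and a continuous $\rho$-equivariant map $f\colon\HH^d\to\HH^N$, such that:
\begin{enumerate}
\item on each chamber $\Delta$, the map $f$ is the restriction of a linear isometric embedding $f_\Delta\colon\RR^{d,1}\to V_1$;
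\item for each wall $P$, the span of $f(P)$ is $W_1$ for some $\FF$-subspace $W\subset V$.
\end{enumerate}
The manifold $M$ is \emph{foldable} if it has a folding along some $\Sigma$.
\end{Def}

Neither $\rho$ nor $f$ is required to be injective.

\paragraph{Examples.}
Let $\Lambda_0=\OO^d$ carry a form $q_0$ of signature $(d-1,1)$ that is positive definite at the other embeddings. Given totally positive $a_1,\dots,a_r\in\OO$, form the orthogonal sums $\Lambda_i=\Lambda_0\oplus\OO e_i$ with $q(e_i)=a_i$. Take a closed manifold $\Pi_i\backslash\HH^d$ with $\Pi_i\subset\Or^+(\Lambda_i)$, and cut it along disjoint embedded hypersurfaces that lift to $\Or^+(\Lambda_i)$-translates of $e_i^\perp$. We call each resulting component a \emph{block}. Its boundary components are quotients of the hyperbolic space of $q_0$ by subgroups of $\Or^+(\Lambda_0)$.

A \emph{hybrid} is a closed manifold obtained from finitely many blocks by boundary identifications that lift to elements of $\Or^+(\Lambda_0)$. This is the construction of \cite{GPS}, which gives non-arithmetic manifolds in every dimension for suitable $a_1,a_2$. The same recipe is used in \cite{Rai,GL}.

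For the second family, let $N=d$ and take a closed manifold $\Pi_0\backslash\HH^d$ with $\Pi_0\subset\Or^+(\Lambda)$. Cut it along disjoint embedded hypersurfaces that lift to hyperplanes $v^\perp$ with $v\in V$, and double one component along its boundary. We call the result a \emph{double}. The manifolds with short systole in \cite{Agol,BT} are of this form.

\begin{Prop}\label{prop:examples}
Hybrids and doubles are foldable.
\end{Prop}
\begin{proof}
A pair $(\rho,f)$ amounts to a flat $\Or^+(\Lambda)$-bundle over $M$ with a section of the associated $\HH^N$-bundle. It can therefore be assembled from such data on the parts of $M$, provided the data are isomorphic along each boundary identification. For a double, give both halves the holonomy and developing map inherited from $\Pi_0\backslash\HH^d$.

For a hybrid, take the orthogonal sum
$$\Lambda=\Lambda_0\oplus\OO e_1\oplus\dots\oplus\OO e_r,$$
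and embed $\Or^+(\Lambda_i)$ in $\Or^+(\Lambda)$ by letting it fix $e_j$ for $j\ne i$. The holonomy and developing map of each block then give data with values in $\Or^+(\Lambda)$ and $\HH^N$.

Consider a boundary component of a block. After translating by $\Or^+(\Lambda_i)$, its developing map is the inclusion of the hyperbolic space of $q_0$. Its holonomy preserves each side of $e_i^\perp$, so it fixes all of $e_1,\dots,e_r$ and lies in $\Or^+(\Lambda_0)$. Thus an identification that lifts to $\Or^+(\Lambda_0)$ is an isomorphism of the boundary data. In both families the walls have rational spans by construction.
\end{proof}

\paragraph{Pieces.}
From now on we fix a folding. For a chamber $\Delta$ and $v\in V_\infty$, define $v_\Delta\in\RR^{d,1}$ by
$$\langle v_\Delta,x\rangle=\langle v,f_\Delta x\rangle\qquad(x\in\RR^{d,1}).$$
When $v_\Delta$ is spacelike, it determines a hyperplane $v_\Delta^\perp\subset\HH^d$.

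Let $T\ge1$. A \emph{$T$-piece} is a pair $(\Delta,v)$ with $v\in\Lambda$, $Q(v)\le T$ and $v_\Delta$ spacelike, such that $v_\Delta^\perp$ meets the interior of $\Delta$. We view it as a labelled copy of $\Delta\cap v_\Delta^\perp$. This is a convex hyperbolic $(d-1)$-manifold with totally geodesic boundary. The group $\Pi$ permutes the $T$-pieces by $g(\Delta,v)=(g\Delta,\rho(g)v)$.

For $x\in\HH^d$, the form $Q$ is positive definite on $\{v\in V_\infty:\langle v,f(x)\rangle=0\}$. Hence, for each compact set $B\subset\HH^d$ and each chamber $\Delta$,
\begin{equation}\label{eq:bounded}
\{v\in V_\infty: Q(v)\le1,\ v_\Delta^\perp\cap B\ne\varnothing\}\quad\text{is bounded.}
\end{equation}
Here one applies the preceding observation to $f_\Delta(x)$ for $x\in B$. In particular, the family of $T$-pieces is locally finite.

\paragraph{Intersection kernel.}
Let $\nu$ be the invariant measure on the space of hyperplanes of $\HH^d$, normalized so that the hyperplanes crossing a geodesic segment $\gamma$ have measure $\ell(\gamma)$. The angle $\psi\in(0,\pi/2]$ of the crossing has density proportional to $\sin\psi\cos^{d-2}\psi$. So the hyperplanes crossing at an angle greater than $a$ have measure $\ell(\gamma)\cos^{d-1}a$.

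For a segment $\gamma$ in a chamber $\Delta$ and $0\le a<\pi/2$, define
$$K_a(\gamma,v)=\begin{cases}1&\text{if $v_\Delta^\perp$ is a hyperplane crossing the interior of $\gamma$ at an angle $>a$,}\\0&\text{otherwise.}\end{cases}$$

\begin{Prop}\label{prop:kernel}
There is a constant $\kappa>0$, the same for all chambers $\Delta$, with the following properties.
\begin{enumerate}
\item The map $v\mapsto v_\Delta^\perp$ sends Lebesgue measure on $\{Q(v)\le1,\ v_\Delta\text{ spacelike}\}$ to $\kappa\nu$.
\item For every segment $\gamma\subset\Delta$ of length at most $1$ and every $a$,
$$\sum_{v\in\Lambda,\ Q(v)\le T}K_a(\gamma,v)=\kappa T^{D/2}\Big(\ell(\gamma)\cos^{d-1}a+O(T^{-1/2})\Big).$$
\end{enumerate}
\end{Prop}
\begin{proof}
The image measure in (1) is nonzero, and it is locally finite by \eqref{eq:bounded}. Every isometry of $\HH^d$ extends, through $f_\Delta$, to an orthogonal transformation of $V_1$. This transformation preserves $Q$ and Lebesgue measure. So the image measure is invariant, and it is a multiple of $\nu$. By Witt's theorem, any two of the embeddings $f_\Delta$ differ by an orthogonal transformation of $V_1$. Hence the multiple does not depend on $\Delta$.

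For (2), equivariance allows us to assume that $\gamma$ lies in a fixed compact set. The sum counts the points of $\Lambda$ in $\sqrt T\,\Omega$, where
$$\Omega=\{v: Q(v)\le1,\ K_a(\gamma,v)=1\}.$$
The sets $\Omega$ are semialgebraic of bounded complexity, and they lie in a fixed ball by \eqref{eq:bounded}. For such a family, Davenport's lemma \cite{Dav} gives the count $T^{D/2}\vol(\Omega)+O(T^{(D-1)/2})$ uniformly. Part (1) computes the volume.
\end{proof}

\section{Joint equidistribution along a crease}\label{sec:crease}
In this section we compare the angles at which pieces reach a wall from its two sides.

\paragraph{Creases and angles.}
Let $P$ be a wall with adjacent chambers $\Delta$ and $\Delta'$, and let $\mathbf n\in\RR^{d,1}$ be its unit normal pointing into $\Delta$. Let $W$ be as in Definition~\ref{def:fold}, and put $U=W^\perp$. The space $U$ is positive definite at every embedding, and $U_\infty$ has dimension
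$$m=n(N+1-d)\ge1.$$
The maps $f_\Delta$ and $f_{\Delta'}$ agree on $\mathbf n^\perp$, and we use them to identify $\mathbf n^\perp$ with $W_1$. The vectors $e=f_\Delta\mathbf n$ and $e'=f_{\Delta'}\mathbf n$ are unit vectors in $U_1$. If $v\in V$ has $W$-component $w$, then
\begin{equation}\label{eq:twosides}
v_\Delta=w+\langle v,e\rangle\mathbf n,\qquad v_{\Delta'}=w+\langle v,e'\rangle\mathbf n .
\end{equation}

A \emph{crease} is a subspace $Y=P\cap l^\perp$ of codimension two in $\HH^d$, where $l\subset W$ is an $\FF$-line on which $q$ is positive. The crease determines both $P$ and $l$. Put $E=l\oplus U$ and
$$\mathcal L_T(Y)=\{v\in\Lambda\cap E: v\notin U,\ Q(v)\le T\}.$$
The form $Q$ is positive definite on $E_\infty$, so this set is finite. We write $|v|=\sqrt{Q(v)}$ on $E_\infty$.

By \eqref{eq:twosides}, a piece $(\Delta,v)$ meets $P$ exactly when $w$ is spacelike. It then meets $P$ along the crease determined by $\FF w$. Hence the $T$-pieces in $\Delta$ with boundary component $Y$ are the pairs $(\Delta,v)$ with $v\in\mathcal L_T(Y)$. The \emph{same} set labels the $T$-pieces in $\Delta'$ with boundary component $Y$.

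Fix a unit vector $u\in l_1$. For $v\in\mathcal L_T(Y)$, put
$$\theta(v)=\arctan\frac{\langle v,e\rangle}{\langle v,u\rangle},\qquad\theta'(v)=\arctan\frac{\langle v,e'\rangle}{\langle v,u\rangle}.$$
The piece $(\Delta,v)$ leaves $Y$ in the direction $\mathbf n-\tan\theta(v)\,u$. The piece $(\Delta',v')$ leaves $Y$ in the direction $-\mathbf n+\tan\theta'(v')\,u$. So their union is bent along $Y$ by the angle $|\theta(v)-\theta'(v')|$.

\begin{Prop}\label{prop:match}
Let $\beta=1/(2m(n+1))$. For every $T\ge1$ and every crease $Y$, there is a permutation $\pi_Y$ of $\mathcal L_T(Y)$ such that
$$|\theta(v)-\theta'(\pi_Yv)|=O(T^{-\beta})\qquad\text{for all }v\in\mathcal L_T(Y).$$
The implied constant does not depend on $Y$.
\end{Prop}

\paragraph{Two elementary lemmas.}
The covering radius of a set in a Euclidean space is the largest distance from a point of the space to that set.

\begin{Lemma}\label{lem:convex}
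Let $L\subset\RR^p$ be a translate of a lattice, with covering radius at most $\eta\le1$. For every convex subset $B$ of the unit ball,
$$\operatorname{covol}(L)\cdot\#(L\cap B)=\vol(B)+O_p(\eta).$$
\end{Lemma}
\begin{proof}
Each Voronoi cell of $L$ lies within $\eta$ of its center. So the union of the cells centered in $B$ differs from $B$ only inside the $\eta$-neighborhood of $\partial B$. By convexity, this neighborhood has volume $O_p(\eta)$.
\end{proof}

\begin{Lemma}\label{lem:sort}
Let $x_1\le\dots\le x_J$ and $y_1\le\dots\le y_J$ lie in an interval $I$. Suppose that both empirical distribution functions are uniformly within $\eta$ of the distribution function of a non-atomic probability measure $\omega$ on $I$. If $\omega$ gives mass at least $2\eta$ to every subinterval of length $\tau$, then $|x_i-y_i|\le\tau$ for all $i$.
\end{Lemma}
\begin{proof}
Suppose that $x_i+\tau<y_i$. At least $i$ of the $x$'s are at most $x_i$, and at most $i-1$ of the $y$'s are at most $x_i+\tau$. Therefore $\omega((x_i,x_i+\tau])\le2\eta-1/J$, a contradiction. The other inequality is symmetric.
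\end{proof}

\paragraph{The height of a crease.}
Let $\mathfrak a\subset l$ be the orthogonal projection of $\Lambda\cap E$ to $l$. It is an $\OO$-lattice in $l$. The \emph{height} of $Y$ is
$$h=\min\{|w|:w\in\mathfrak a,\ w\ne0\}.$$

\begin{Lemma}\label{lem:height}
The following hold uniformly in $Y$.
\begin{enumerate}
\item The lattice $\Lambda\cap U$ has covering radius $O(1)$ in $U_\infty$, and $\Lambda\cap E$ has covering radius $O(h+1)$ in $E_\infty$.
\item Every nonzero $w\in\mathfrak a$ with $Q(w)\le T$ satisfies $q(w)\gg h^{2n}T^{1-n}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first assertion holds because there are finitely many $\Pi$-orbits of walls. Choose $w_0\in\mathfrak a$ with $|w_0|=h$. Multiplying $w_0$ by a fixed integral basis of $\OO$ gives $n$ independent vectors in $\mathfrak a$, each of length $O(h)$. So $\mathfrak a$ has covering radius $O(h)$ in $l_\infty$. To approximate a point of $E_\infty$, first approximate its $l_\infty$-component by a point of $\mathfrak a$, and then correct the $U_\infty$-component by a vector of $\Lambda\cap U$. This proves (1).

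For (2), the lattice $\OO w\subseteq\mathfrak a$ has covolume $\sqrt{\operatorname{disc}\FF}\,\prod_i\sigma_i(q(w))^{1/2}$ in $l_\infty$. Minkowski's convex body theorem gives $\prod_i\sigma_i(q(w))\gg h^{2n}$. The factors with $i\ge2$ are positive and at most $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
We may assume that $T$ is large. There are two cases, according to the height.

\smallskip\noindent\emph{Case 1: $h\le T^{1/2-\beta}$.}
After scaling by $T^{-1/2}$, the lattice $\Lambda\cap E$ has covering radius $O(T^{-\beta})$. The set $\mathcal L_T(Y)$ becomes the set of its points in the unit ball of $E_\infty$ with $\langle v,u\rangle\ne0$.

For $x\in(-\pi/2,\pi/2)$, the part of the ball where $\theta\le x$ is a union of two disjoint convex sets, one for each sign of $\langle v,u\rangle$. Since $u$ and $e$ are orthonormal, this part occupies the fraction $(x+\pi/2)/\pi$ of the volume. By Lemma~\ref{lem:convex}, the distribution function of $\theta$ on $\mathcal L_T(Y)$ is within $O(T^{-\beta})$ of the uniform one. The same holds for $\theta'$.

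List $\mathcal L_T(Y)$ in increasing order of $\theta$, and again in increasing order of $\theta'$. Let $\pi_Y$ send the first list to the second. Lemma~\ref{lem:sort} gives the required bound.

\smallskip\noindent\emph{Case 2: $h>T^{1/2-\beta}$.}
Here we permute separately the vectors with a given component $w\in\mathfrak a\setminus\{0\}$. These vectors are $w+z$, where $z$ runs over the points of a translate of $\Lambda\cap U$ in the ball of $U_\infty$ of radius
$$R=\sqrt{T-Q(w)}\le\sqrt T.$$
They all have the same value $s$ of $\langle v,u\rangle$, and $s^2=q(w)$. By Lemma~\ref{lem:height}(2),
\begin{equation}\label{eq:slarge}
|s|\gg T^{1/2-n\beta}.
\end{equation}

We claim that some permutation $z\mapsto z'$ of these points satisfies
\begin{equation}\label{eq:fiber}
|\langle z,e\rangle-\langle z',e'\rangle|=O\big(T^{1/2-1/(2m)}\big).
\end{equation}
If $R$ is bounded, the identity will do. Otherwise, let $\omega$ be the distribution of one coordinate of a uniformly random point in the unit ball of $\RR^m$. Its density is proportional to $(1-x^2)^{(m-1)/2}$, so it gives mass $\gg\tau^m$ to each subinterval of $[-1,1]$ of length $\tau$. By Lemmas~\ref{lem:convex} and~\ref{lem:height}(1), the distribution functions of $\langle z,e\rangle/R$ and $\langle z,e'\rangle/R$ are both within $O(1/R)$ of that of $\omega$. Lemma~\ref{lem:sort} now bounds the left side of \eqref{eq:fiber} by $O(R^{1-1/m})$. This proves the claim.

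The function $\arctan$ is $1$-Lipschitz. So \eqref{eq:slarge} and \eqref{eq:fiber} give
$$|\theta(w+z)-\theta'(w+z')|=O\big(T^{n\beta-1/(2m)}\big)=O(T^{-\beta}).\qedhere$$
\end{proof}

\section{The construction I: hypersurfaces}\label{sec:hyper}
We now join the $T$-pieces. Throughout this section $T$ is large, and $\eps=\eps(T)$ is a fixed multiple of $T^{-\beta}$ that bounds the angles in Proposition~\ref{prop:match}.

\paragraph{Step 1: Pass to a finite cover.}
The graph dual to the walls is a tree, so the chambers can be colored black and white with adjacent chambers of different colors. Let $\Pi'\subseteq\Pi$ be the subgroup of elements that preserve the orientation and the coloring, and that act trivially on $\Lambda/3\Lambda$ through $\rho$. It has finite index, and it does not depend on $T$. Put $M'=\Pi'\backslash\HH^d$. At each wall, we take $\Delta$ to be the black chamber.

\begin{Claim}\label{cl:stab}
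If $g\in\Pi'$ preserves a crease $Y$, then it fixes each piece that has $Y$ as a boundary component.
\end{Claim}
\begin{proof}
The element $g$ preserves the wall containing $Y$, and it preserves both adjacent chambers because of the coloring. So $\rho(g)$ preserves $l$, $U$ and the positive definite lattice $L=\Lambda\cap E$. It therefore has finite order on $L$. Since $3\Lambda\cap L=3L$, it acts trivially on $L/3L$. By Minkowski's lemma on finite subgroups of $\mathrm{GL}(L)$, it is the identity on $L$.
\end{proof}

\paragraph{Step 2: Glue the pieces.}
Choose a permutation $\pi_Y$ as in Proposition~\ref{prop:match} for one crease in each $\Pi'$-orbit, and transport it to the other creases by $\Pi'$. By Claim~\ref{cl:stab}, this is well defined. In the disjoint union of all $T$-pieces, glue $(\Delta,v)$ to $(\Delta',\pi_Yv)$ along $Y$, for every $Y$ and every $v\in\mathcal L_T(Y)$.

Each boundary component of each piece is used exactly once. The result is therefore a hyperbolic $(d-1)$-manifold $\widetilde S_T$ without boundary. It comes with an action of $\Pi'$ and an equivariant map
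$$p\colon\widetilde S_T\to\HH^d,$$
which is isometric on each piece and bends by at most $\eps$ along each crease. The map $p$ is proper, because the pieces are locally finite. Hence $S_T=\Pi'\backslash\widetilde S_T$ is a closed hyperbolic manifold, possibly disconnected. We call the components of $\widetilde S_T$ \emph{leaves}.

\paragraph{Step 3: Control the geometry.}

\begin{Claim}\label{cl:chord}
Let $x\ne y$ be points of a leaf, joined by a geodesic $\gamma$ of that leaf. Then
$$\dist(p(x),p(y))\ge(1-O(\eps^2))\,\ell(\gamma),$$
and the segment $[p(x),p(y)]$ makes an angle $O(\eps)$ with the initial direction of $p\circ\gamma$.
\end{Claim}
\begin{proof}
The path $p\circ\gamma$ is a broken geodesic with exterior angles at most $\eps$. Distinct boundary components of a piece lie in distinct walls. So all segments of the path, except possibly the first and the last, have length at least $c_0$.

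Let $r$ be the distance from $p(x)$ along the path, and let $\alpha$ be the angle between the path and the outward radial direction. On the first segment $\alpha=0$. On every segment $r'=\cos\alpha$, and $\sinh r\sin\alpha$ is constant. As long as $\alpha\le\pi/3$, the quantity $\sin\alpha$ therefore decreases along each segment, and a segment of length at least $c_0$ multiplies it by at most $e^{-c_0/2}$. A corner increases it by at most $\eps$. For small $\eps$, induction on the segments gives
$$\sin\alpha\le\frac{\eps}{1-e^{-c_0/2}},\qquad\alpha\le\frac\pi3,$$
along the whole path. Integrating $r'=\cos\alpha$ proves the first assertion. The second is the bound on the final value of $\alpha$ for the reversed path.
\end{proof}

In particular, a leaf contains no geodesic loop. So it is isometric to $\HH^{d-1}$, and $p$ restricts to a bi-Lipschitz embedding of it. It follows that every component of $S_T$ is $\pi_1$-injective in $M'$.

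\begin{Claim}\label{cl:smooth}
The map $S_T\to M'$ is homotopic to a smooth immersion that is $O(\eps)$-geodesic on each component. Away from the creases, the two maps are $O(\eps)$-close in the $C^1$ sense.
\end{Claim}
\begin{proof}
Use Fermi coordinates $(\xi,y)\in\RR^2\times Y$ around a crease $Y$ in $\HH^d$, and Fermi coordinates $(s,y)\in\RR\times Y$ around its copy in $\widetilde S_T$. Let $2b\le\eps$ be the bending angle. After a rotation of the $\xi$-plane, the map $p$ is given for $|s|\le c_0/3$ by
$$(s,y)\mapsto\big((s\cos b,\ |s|\sin b),\,y\big).$$
Replace $|s|$ by a fixed smooth even function that equals $|s|$ for $|s|\ge c_0/4$. The new map is $O(\eps)$-close in $C^2$ to the totally geodesic isometric embedding $(s,y)\mapsto((s,0),y)$. This estimate is uniform in $y$, since everything is invariant under the isometries of $Y$. The collars are disjoint in $\widetilde S_T$ and the modification is $\Pi'$-equivariant, so it descends to $S_T$.
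\end{proof}

\paragraph{Step 4: Apply the kernel.}
Let $\mathcal F(M')$ be the bundle of positively oriented orthonormal frames, and let $L^1$ be its Liouville probability measure. A piecewise geodesic hypersurface $S$ determines a measure $\mu_S$ on $\mathcal F(M')$: choose a point of $S$ according to volume, and a uniformly random frame whose first $d-1$ vectors are tangent to $S$. We use the same notation for hyperplanes in $\HH^d$.

\begin{Claim}\label{cl:equi}
There is $\kappa'>0$ such that $T^{-D/2}\mu_{S_T}\to\kappa'L^1$ as $T\to\infty$.
\end{Claim}
\begin{proof}
Let $F$ be continuous on $\mathcal F(M')$. Choose a compactly supported continuous function $\widetilde F$ on $\mathcal F(\HH^d)$ whose $\Pi'$-translates sum to $F$. For a chamber $\Delta$ and a hyperplane $H$, let $K^F_\Delta(H)$ be the integral of $\widetilde F$ against the part of $\mu_H$ lying over the interior of $\Delta$. Then
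$$\int F\,d\mu_{S_T}=\sum_\Delta\ \sum_{v\in\Lambda,\ Q(v)\le T}K^F_\Delta(v_\Delta^\perp),$$
where a term is zero if $v_\Delta$ is not spacelike. Only finitely many chambers contribute.

Each $K^F_\Delta$ is bounded and compactly supported, and it is continuous except when $H$ is a wall. By \eqref{eq:bounded}, the inner sum divided by $T^{D/2}$ is a Riemann sum for a bounded, compactly supported, almost everywhere continuous function on $V_\infty$. Proposition~\ref{prop:kernel}(1) gives
$$T^{-D/2}\int F\,d\mu_{S_T}\longrightarrow\kappa\sum_\Delta\int K^F_\Delta\,d\nu=\kappa\iint\widetilde F\,d\mu_H\,d\nu(H).$$
The measure $\int\mu_H\,d\nu(H)$ on $\mathcal F(\HH^d)$ is invariant under orientation-preserving isometries, so it is a positive multiple of Liouville measure.
\end{proof}

\paragraph{Step 5: Proof of the main theorem.}
It remains to select one component of $S_T$.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
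Let $g_t$ be the frame flow on $\mathcal F(M')$, and let $S$ be any component of $S_T$. The intrinsic frame flow of the hyperbolic manifold $S$ preserves its Liouville measure. An orbit segment of length $t$ crosses at most $1+t/c_0$ creases, and each crossing rotates the image frame by at most $\eps$. Hence, for fixed $t$ and continuous $F$,
\begin{equation}\label{eq:invariant}
\int(F\circ g_t-F)\,d\mu_S^1\longrightarrow0\qquad(T\to\infty),
\end{equation}
uniformly over the components $S$.

Choose a component $S$ at random, with probability proportional to its volume, and let $\mathbf P_T$ be the law of $\mu_S^1$. This is a probability measure on the compact space of probability measures on $\mathcal F(M')$. Let $\mathbf P$ be a limit point as $T\to\infty$. By \eqref{eq:invariant}, it is carried by $g_t$-invariant measures. By Claim~\ref{cl:equi}, its barycenter is $L^1$. The frame flow is ergodic for $L^1$ by Moore's theorem \cite{Moore}, so $L^1$ is an extreme point of the set of invariant probability measures. Therefore $\mathbf P$ is the point mass at $L^1$.

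We can thus choose $T_j\to\infty$ and components $S_j$ of $S_{T_j}$ with $\mu_{S_j}^1\to L^1$. Smooth them by Claim~\ref{cl:smooth} and project to $M$. The resulting immersions are $\pi_1$-injective and equidistribute. They are $\eps_j$-geodesic, where $\eps_j$ is a fixed multiple of $T_j^{-\beta}$. Finally, Claim~\ref{cl:equi} gives $\vol(S_j)=O(T_j^{D/2})$. The theorem follows with $\delta=2\beta/D$.
\end{proof}

\section{The construction II: the general case}\label{sec:general}

\begin{Lemma}\label{lem:inherit}
Every component $S$ of $S_T$ is foldable.
\end{Lemma}
\begin{proof}
The creases project to a closed embedded totally geodesic hypersurface in the hyperbolic manifold $S$. The universal cover of $S$ is a leaf, and its chambers are the pieces that it contains. The map $f\circ p$ is continuous and equivariant for the restriction of $\rho$ to $\pi_1(S)$. On each piece it is the restriction of a linear isometric embedding. The image of a crease $Y=P\cap l^\perp$ spans the real form of the $\FF$-subspace $W\cap l^\perp$.
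\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We use induction on $d-k$. Theorem~\ref{thm:main} is the case $d-k=1$. Let $d-k\ge2$, and take the immersions $\phi_j\colon S_j\to M$ constructed above.

Push the uniform measure on $\Gr_k(S_j)$ forward by $d\phi_j$. Up to an error tending to zero, this amounts to choosing a random tangent hyperplane of $\phi_j$ and then a uniformly random $k$-plane inside it. These measures therefore converge to the uniform measure on $\Gr_k(M)$.

By Lemma~\ref{lem:inherit} and induction, there are $\pi_1$-injective $\eps_j$-geodesic immersions $\psi_j$ of closed hyperbolic $k$-manifolds into $S_j$, whose measures are as close as we wish to the uniform measure on $\Gr_k(S_j)$. We choose them so close that the compositions $\phi_j\circ\psi_j$ equidistribute. These compositions are $\pi_1$-injective. They are $O(\eps_j)$-geodesic, because
$$\nabla d(\phi_j\circ\psi_j)=d\phi_j\circ\nabla d\psi_j+\nabla d\phi_j(d\psi_j,d\psi_j).$$

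Now suppose that $M$ is not arithmetic. By \cite{BFMS}, it has finitely many maximal proper closed totally geodesic submanifolds of dimension at least two. Their union $Z$ is a closed set of volume zero.

Suppose that a $\pi_1$-injective $\eps$-geodesic immersion $\phi\colon S\to M$ is homotopic into a proper closed totally geodesic submanifold. Then a lift of $\phi$ stays at bounded distance from a totally geodesic subspace $\widetilde Z\subset\HH^d$ lying over $Z$. Complete geodesics of $S$ map to curves of geodesic curvature $O(\eps)$. Each such curve in $\HH^d$ stays within $O(\eps)$ of the geodesic with the same endpoints, and that geodesic lies in $\widetilde Z$. So $\phi(S)$ lies in the $O(\eps)$-neighborhood of $Z$. In an equidistributing sequence with $\eps_j\to0$, this can happen only finitely often.
\end{proof}

Corollary~\ref{cor:nonarith} follows by applying Theorem~\ref{thm:general}, with $k=d-1$, to a closed non-arithmetic hybrid from \cite{GPS}.

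\section{Approximation by cubulations}\label{sec:cube}
Here we apply the kernel to intersections between geodesics and leaves. As in \cite{TZ}, nearly tangent intersections need separate attention. In our setting, they are the only ones that may fail to separate the endpoints of the geodesic.

\paragraph{Counting separating leaves.}
By Claim~\ref{cl:chord}, each leaf is a properly embedded topological hyperplane. It therefore separates $\HH^d$ into two components. For points $x,y$ lying on no leaf, let $s_T(x,y)$ be the number of leaves that separate them.

\begin{Prop}\label{prop:separate}
For all large $T$ and all such $x,y$,
$$\left|\frac{s_T(x,y)}{\kappa T^{D/2}}-\dist(x,y)\right|=O\big(T^{-2\beta}(\dist(x,y)+1)\big).$$
\end{Prop}
\begin{proof}
A small perturbation of $x$ and $y$ does not change $s_T(x,y)$. So we may assume that $\gamma=[x,y]$ is transverse to all walls and $T$-pieces, and misses the boundaries of the pieces.

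Let $I_a$ be the number of pieces that cross $\gamma$ at an angle greater than $a$. Divide $\gamma$ into $O(\ell(\gamma)+1)$ segments of length at most $1$, each contained in a chamber and with endpoints on no piece. Summing Proposition~\ref{prop:kernel}(2) over these segments gives
\begin{equation}\label{eq:crossings}
I_a=\kappa T^{D/2}\Big(\ell(\gamma)\cos^{d-1}a+O\big(T^{-1/2}(\ell(\gamma)+1)\big)\Big).
\end{equation}

Every separating leaf meets $\gamma$, so $s_T(x,y)\le I_0$. Conversely, suppose that a leaf meets $\gamma$ at two distinct points. By Claim~\ref{cl:chord}, its angle with $\gamma$ at each of them is at most some $a=O(\eps)$. A leaf crossing at an angle greater than $a$ therefore meets $\gamma$ exactly once, and so it separates $x$ from $y$. Hence $s_T(x,y)\ge I_a$.

Since $\cos^{d-1}a=1-O(T^{-2\beta})$ and $2\beta\le1/2$, the proposition follows from \eqref{eq:crossings}.
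\end{proof}

\paragraph{The dual cube complex.}
We use Sageev's construction \cite{Sag1,Sag2} in the following form; see also \cite{HW}. Take a locally finite, $\Pi$-invariant, indexed family of properly embedded topological hyperplanes in $\HH^d$, each equipped with its two closed half-spaces. Suppose that there are finitely many orbits, and that each member is quasi-isometrically embedded and has cocompact stabilizer. Then $\Pi$ acts cocompactly on the dual $\mathrm{CAT}(0)$ cube complex $X$. A point lying on no member determines a vertex of $X$, equivariantly. The distance between the vertices determined by two such points is the number of members separating them.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Choose representatives $g_1,\dots,g_J$ for $\Pi/\Pi'$, and take the family of all translates $g_iH$, where $H$ is a leaf of $\widetilde S_T$. This family satisfies the hypotheses above, by Step 2 and Claim~\ref{cl:chord}. Choose a point $x$ on no member, and let $o$ be its vertex in the dual complex $X$. For every $g\in\Pi$,
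$$\dist_X(o,go)=\sum_{i=1}^J s_T(g_i^{-1}x,\ g_i^{-1}gx).$$
Put $t=(J\kappa T^{D/2})^{-1}$. Proposition~\ref{prop:separate} gives
$$\big|t\cdot\dist_X(o,go)-\dist(x,gx)\big|=O\big(T^{-2\beta}(\dist(x,gx)+1)\big).$$
For $T$ large in terms of $\lambda$, this is the required estimate. Its lower bound also shows that the action on $X$ is proper.
\end{proof}

\end{document}
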